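\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bettideg}{\operatorname{\beta-deg}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\xra}{\xrightarrow}
\newcommand{\shift}{\mathsf{\Sigma}}
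\newcommand{\MF}{\mathsf{MF}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfI}{\mathsf{I}}

\begin{document}

\title[Modules of small Betti degree]{Modules of small Betti degree \\ over complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Avramov and Buchweitz conjectured that a module of complexity $c$ over a complete intersection has Betti degree at least $2^{c-1}$. We prove this for $c=3$. For each $c\ge 4$, and in every characteristic, we construct modules of Betti degree $2^{\lceil c/2\rceil}$. Over artinian rings of codimension $c$ in characteristic zero, the growth rate $\sqrt2$ of these examples is the least possible if and only if the conjectured bound of Buchweitz, Greuel, and Schreyer on the size of matrix factorizations holds in every even number of variables.
\end{abstract}

\keywords{Betti degree, complete intersection ring, complexity, matrix factorization}
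\subjclass[2020]{13D02 (primary); 13C14, 13D09, 20C20 (secondary)}

\maketitle

\section{Introduction}

In this paper we determine the complexities for which the Betti degree conjecture holds, and construct modules whose Betti degree is roughly the square root of the conjectured minimum.

Let $R$ be a complete intersection local ring and $M$ a finitely generated $R$-module of infinite projective dimension. There are an integer $c\ge1$, the \emph{complexity} of $M$, and a number $\bettideg M>0$, its \emph{Betti degree}, for which the Betti numbers of $M$ satisfy
\begin{equation}
\label{eq:growth}
\beta^R_i(M)\sim\frac{\bettideg M}{2^{c-1}(c-1)!}\,i^{c-1}\qquad\text{as $i\to\infty$;}
\end{equation}
see \cite{Gu,Av1} and \cite[\S7]{AB}. The residue field of an artinian complete intersection of codimension $c$ has complexity $c$ and Betti degree $2^{c-1}$. Avramov and Buchweitz \cite[Conjecture~7.5]{AB} predicted that no module does better.

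\begin{conj}
\label{conj:BDC}
Over a complete intersection, every finitely generated module of complexity $c\ge1$ has Betti degree at least $2^{c-1}$.
\end{conj}

They verified this for $c\le2$, and Avramov \cite{Av2} proved it for graded rings all of whose relations are quadrics. It is the last of five conjectures disproved by Iyengar and Walker \cite{IW}. Their counterexamples require $c\ge8$ and residual characteristic different from two. They have Betti degree $\frac{63}{64}\cdot 2^{c-1}$, and in characteristic zero the method can be pushed to about $1.96^c$. The restriction on the characteristic is essential for the other four conjectures: VandeBogert \cite{VB} recently proved them in characteristic two, over regular rings and for elementary abelian $2$-groups.

Conjecture~\ref{conj:BDC} behaves differently. Theorem~\ref{thm:quadric} below exhibits, over any field and for each $c\ge2$, artinian complete intersections over which the Betti degrees of the modules of complexity $c$ are precisely the positive multiples of
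\[
2^{\lceil c/2\rceil}\,.
\]
Theorem~\ref{thm:three} proves the conjecture for $c=3$. Together with the result of Avramov and Buchweitz this settles every case: \emph{in each characteristic, Conjecture~\ref{conj:BDC} is true for $c\le3$ and false for each $c\ge4$.}

The rings in Theorem~\ref{thm:quadric} have one quadratic relation. Theorem~\ref{thm:deep} treats rings whose relations have high order, such as group algebras of abelian $p$-groups whose cyclic factors have order at least five. Over these we find modules of Betti degree $2^{\lceil 3c/4\rceil}$, and of Betti degree $2^{\lceil c/2\rceil+1}$ in characteristic two.

How much further one can go is governed by a second conjecture. It concerns matrix factorizations, whose definition is recalled in Section~\ref{sec:mf}.

\begin{conj}
\label{conj:BGS}
Let $k$ be an algebraically closed field and $W\in k[[t_1,\dots,t_c]]$ a power series that defines an isolated singularity. Every non-zero reduced matrix factorization of $W$ has size at least $2^{\lfloor (c-1)/2\rfloor}$.
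\end{conj}

This is the matrix factorization form of a conjecture of Buchweitz, Greuel, and Schreyer \cite{BGS}; see \cite{Er} for a discussion and for known cases. Eisenbud, Peeva, and Schreyer \cite[Conjecture~4.2]{EPS} used it to propose a replacement for Conjecture~\ref{conj:BDC}, by passing from a module to a matrix factorization of a generic relation of the ring. We show that this passage can be reversed at the cost of a factor of two; see Theorem~\ref{thm:realize}. Theorem~\ref{thm:BGS} deduces that in characteristic zero the two problems are equivalent. Namely, the least Betti degree in complexity $c$, over artinian rings of codimension $c$, grows at the rate $\sqrt2$ if and only if Conjecture~\ref{conj:BGS} holds for all even $c$.

Our results fall short of the main problems left open in \cite{IW}. They do not decide the topological conjectures of Carlsson and Halperin, nor whether ranks of finite free complexes admit a uniform exponential lower bound. Moreover, beyond complexity four, the optimality of our examples among all rings depends on Conjecture~\ref{conj:BGS}, which we do not prove.

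The examples grew out of the construction in \cite{IW}, which takes the cone of a Lefschetz element in an exterior algebra. One quadratic relation deforms that algebra to a Clifford algebra, in which the same element becomes semisimple with a very small kernel; see Remark~\ref{rem:lefschetz}. The general construction combines this observation with Tougeron's implicit function theorem \cite{To} and a device for realizing direct summands used by Thomason \cite{Th}.

\section{Matrix factorizations of sums of products}
\label{sec:mf}

In this section we collect the results on matrix factorizations on which the examples rest. Throughout, $(S,\fn,K)$ is a complete regular local ring with regular system of parameters $t_1,\dots,t_c$, and $W$ is a non-zero element of $\fn^2$.

A \emph{matrix factorization} of $W$ is a $\mathbb Z/2$-graded free $S$-module $F=F_0\oplus F_1$ of finite rank, with an odd endomorphism $D$ satisfying $D^2=W$. Its \emph{size} is the common rank of $F_0$ and $F_1$, and it is \emph{reduced} if $D(F)\subseteq\fn F$. We write $\MF(W)$ for the homotopy category of matrix factorizations. It is triangulated and $\shift^2$ is the identity. Each object $X=(F,D)$ is isomorphic in $\MF(W)$ to a reduced factorization, whose size is
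\[
\size X:=\tfrac12\rank_K\operatorname{H}(F\otimes_SK)\,.
\]
See \cite{Ei,Bu} for these facts.

The next result is due to Tougeron \cite{To}. The proof is short, so we include it.

\begin{proposition}
\label{prp:tougeron}
Let $G\in S[[X_1,\dots,X_m]]$, let $x=(x_1,\dots,x_m)$ be elements of $\fn$, and let $J$ be the ideal generated by the elements $\delta_j:=(\partial G/\partial X_j)(x)$. If $W-G(x)$ is in $\fn J^2$, then $W=G(x')$ for some $x'$ with $x'_j-x_j\in\fn J$ for all $j$.
\end{proposition}

\begin{proof}
Write $W-G(x)=\sum_{j,l}\delta_j\delta_lg_{jl}$ with $g_{jl}\in\fn$. Let $U=(U_{jl})$ be indeterminates and set $h_j=\sum_l\delta_lU_{jl}$. Taylor expansion gives
\[
G(x+h)-G(x)=\sum_{j,l}\delta_j\delta_l\bigl(U_{jl}+H_{jl}(U)\bigr)
\]
with each $H_{jl}$ in $(U)^2S[[U]]$. The map $U\mapsto g-H(U)$ is an $\fn$-adic contraction on the set of matrices with entries in $\fn$. It thus has a fixed point, and the corresponding $x'=x+h$ is as required.
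\end{proof}

\begin{corollary}
\label{cor:products}
Let $a_1,\dots,a_s,b_1,\dots,b_s$ be elements of $\fn$ and $J$ the ideal they generate. If $W-\sum_ia_ib_i$ is in $\fn J^2$, then $W$ has a reduced matrix factorization of size $2^{s-1}$.
\end{corollary}

\begin{proof}
Proposition~\ref{prp:tougeron}, applied to $G=\sum_iX_iY_i$, gives $W=\sum_{i=1}^sa'_ib'_i$ with $a'_i,b'_i\in\fn$. Let $F$ be the exterior algebra of $S^s$, and let $D$ be the sum of contraction with $a'$ and multiplication by $b'$. Then $D^2=W$ and $D(F)\subseteq\fn F$.
\end{proof}

The corollary is of use even when $\sum_ia_ib_i=0$, provided $J$ is large.

\begin{corollary}
\label{cor:deep}
Assume $W$ is in $\fn(t_1^2,\dots,t_c^2)^2$. Then $W$ has a reduced matrix factorization of size $2^{s-1}$ for $s=\lceil 3c/4\rceil$. When $\chr S=2$ it also has one for $s=\lceil c/2\rceil+1$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:products} it suffices to find a relation $\sum_{i=1}^sa_ib_i=0$, with factors in $\fn$, in which each $t_j^2$ occurs, up to sign, as a factor. The relation
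\[
(t_1t_2+t_3t_4)(t_1t_2-t_3t_4)-t_1^2\cdot t_2^2+t_3^2\cdot t_4^2=0
\]
accounts for four variables with three products. Use it for $\lfloor c/4\rfloor$ disjoint sets of four variables, and add a product $t_j^2\cdot 0$ for each remaining variable. The number of products is $c-\lfloor c/4\rfloor=\lceil3c/4\rceil$.

When $\chr S=2$, set $n=\lfloor c/2\rfloor$ and use
\[
\Bigl(\sum_{i=1}^nt_{2i-1}t_{2i}\Bigr)\cdot\Bigl(\sum_{i=1}^nt_{2i-1}t_{2i}\Bigr)+\sum_{i=1}^nt_{2i-1}^2\cdot t_{2i}^2=0\,,
\]
adding the product $t_c^2\cdot0$ if $c$ is odd.
\end{proof}

In what follows $q_c$ denotes the split quadratic form
\begin{equation}
\label{eq:q}
q_c:=
\begin{cases}
t_1t_2+\dots+t_{c-1}t_c&\text{if $c$ is even,}\\
t_1t_2+\dots+t_{c-2}t_{c-1}+t_c^2&\text{if $c$ is odd.}
\end{cases}
\end{equation}

\begin{proposition}
\label{prp:clifford}
Assume $W-q_c$ is in $\fn^3$. Then $W$ has a reduced matrix factorization of size $2^{\lceil c/2\rceil-1}$. Moreover, each morphism $\varphi\colon X\to Y$ in $\MF(W)$ satisfies
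\[
\size\cone(\varphi)\equiv\size X+\size Y\pmod{2^{\lceil c/2\rceil}}\,.
\]
\end{proposition}

\begin{proof}
The form $q_c$ is a sum of $\lceil c/2\rceil$ products whose factors generate $\fn$. The first assertion is thus a case of Corollary~\ref{cor:products}.

For the second, call a finite dimensional $\mathbb Z/2$-graded $K$-vector space $V$ a \emph{Clifford module} for $q_c$ if it is equipped with odd operators $T_1,\dots,T_c$ such that $(\sum_it_iT_i)^2=q_c$ as polynomials in the $t_i$. We claim that $2^{\lceil c/2\rceil}$ then divides $\rank_KV$. This is vacuous for $c=0$, and holds for $c=1$ because $T_1$ is odd and invertible. For $c\ge2$ one has $T_1^2=0=T_2^2$ and $T_1T_2+T_2T_1=1$, so $\Ker T_1$ has half the rank of $V$. The remaining $T_i$ anticommute with $T_1$, and hence make $\Ker T_1$ a Clifford module for $q_{c-2}$. The claim follows by induction.

We may assume $X=(F,D)$ and $Y=(F',D')$ are reduced. Reading the equation $D^2=W$ modulo $\fn^3$ shows that the linear part of $D$ makes $F/\fn F$ a Clifford module for $q_c$, and the same goes for $F'/\fn F'$. Reading $D'\varphi=\varphi D$ modulo $\fn^2$ shows that $\bar\varphi=\varphi\otimes_SK$ commutes with the operators $T_i$. The image of $\bar\varphi$ is thus a Clifford module, so $2^{\lceil c/2\rceil}$ divides $\rank\bar\varphi$.

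The homology of $\cone(\varphi)\otimes_SK$ is the sum of the kernel and the cokernel of $\bar\varphi$. Therefore $\size\cone(\varphi)=\size X+\size Y-\rank\bar\varphi$.
\end{proof}

\section{The generic hypersurface}
\label{sec:generic}

In this section we express Betti degrees as sizes of matrix factorizations, and prove that each size occurs after doubling.

We use the following standard properties of cohomology operators; see \cite{Gu}, \cite[\S1]{Ei}, \cite{AS}, and \cite[\S9.1]{Av3}. Let $g_1,\dots,g_m$ be a regular sequence in a local ring $P$ with residue field $k$, set $B=P/(g_1,\dots,g_m)$, and let $M$ and $N$ be finitely generated $B$-modules. Lift the differential of a $B$-free resolution of $M$ to $P$ and write its square as $\sum_ig_i\tau_i$. The maps $\tau_i$ induce operators $\chi_1,\dots,\chi_m$ of degree two that make $\Ext_B(M,N)$ a graded module over $P[\chi_1,\dots,\chi_m]$.
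\begin{enumerate}[\quad\rm(a)]
\item The operators commute with Yoneda products and with flat base change.
\item For $C=P/(g_1,\dots,g_{m-1})$ there is an exact sequence
\[
\qquad\cdots\to\Ext^{n-2}_B(M,N)\xra{\chi_m}\Ext^n_B(M,N)\to\Ext^n_C(M,N)\to\Ext^{n-1}_B(M,N)\to\cdots
\]
in which the map to $\Ext^n_C(M,N)$ is restriction of scalars. Up to sign, it is linear over $P[\chi_1,\dots,\chi_{m-1}]$.
\item If $\pd_PM$ is finite, then $\Ext_B(M,k)$ is finitely generated over $k[\chi_1,\dots,\chi_m]$.
\end{enumerate}

Now fix a local ring $(P,\fn,k)$ and a regular sequence $f_1,\dots,f_c$ in $\fn$. Set $R=P/(f_1,\dots,f_c)$ and write $\chi_1,\dots,\chi_c$ for the corresponding operators. Let $z_2,\dots,z_c$ be indeterminates, put $z_1=1$, and let $S$ be the completion of the local ring $P[z]_{\fn P[z]}$. It is flat over $P$, with maximal ideal $\fn S$ and residue field $K=k(z_2,\dots,z_c)$. The \emph{generic relation} and the \emph{generic hypersurface} of $R$ are
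\[
W:=f_1+z_2f_2+\dots+z_cf_c\qquad\text{and}\qquad A:=S/(W)\,.
\]
For an $R$-module $M$ we view $M':=S\otimes_PM$ as an $A$-module. We write $\eta$ for the cohomology operator of $A$, and $\mathcal U$ for the set of homogeneous polynomials in $P[\chi_1,\dots,\chi_c]$ that do not have all their coefficients in $\fn$.

The next result is a local form of the description of modules over complete intersections by matrix factorizations; compare \cite{BW}.

\begin{proposition}
\label{prp:localize}
Let $M$ be a finitely generated $R$-module and $N$ an $R$-module of finite length. The natural map $\Ext_R(M,N)\to\Ext_A(M',N')$ carries the action of $\chi_i$ to that of $z_i\eta$, and induces an isomorphism
\[
\mathcal U^{-1}\Ext_R(M,N)\cong\Ext_A(M',N')[\eta^{-1}]\,.
\]
\end{proposition}

\begin{proof}
The elements $W,f_2,\dots,f_c$ form a regular sequence in $S$. For $1\le j\le c$ set $A_j=S/(W,f_2,\dots,f_j)$, so that $A_1=A$ and $A_c=R'$. Let $\eta_1,\dots,\eta_j$ be the cohomology operators of $A_j$ for this sequence; thus $\eta_1=\eta$ when $j=1$. The identity
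\[
\sum_{i=1}^cf_i\tau_i=W\tau_1+\sum_{i=2}^cf_i(\tau_i-z_i\tau_1)
\]
shows that over $A_c$ one has $\eta_1=\chi_1$ and $\eta_i=\chi_i-z_i\chi_1$ for $i\ge2$. By (b), restriction to $A$ commutes with $\eta_1$ and annihilates the multiples of $\eta_2,\dots,\eta_c$. This is the first assertion.

Set $E=\Ext_R(M,N)[\chi_1^{-1}]$ and $E_j=\Ext_{A_j}(M',N')[\eta_1^{-1}]$. As $E$ is annihilated by a power of $\fn$, flat base change identifies $E_c$ with the localization of $E[z]:=P[z]\otimes_PE$ at $\fn P[z]$.

The elements $z_i-\chi_i/\chi_1$, taken in any order, act on $E[z]$ as a regular sequence. The quotient is $E$, with $z_i$ acting as $\chi_i/\chi_1$. After localizing, we find that $\eta_j$ acts injectively on $E_c/(\eta_{j+1},\dots,\eta_c)E_c$ for $2\le j\le c$, and that
\[
E_c/(\eta_2,\dots,\eta_c)E_c\cong\mathcal U^{-1}\Ext_R(M,N)\,.
\]
Finally, invert $\eta_1$ in the exact sequences (b). Descending induction on $j$ gives $E_j\cong E_c/(\eta_{j+1},\dots,\eta_c)E_c$, and the case $j=1$ is the desired isomorphism.
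\end{proof}

\begin{corollary}
\label{cor:betti}
Assume that $R$ is a complete intersection and $M$ is a finitely generated $R$-module with $\pd_PM$ finite. For $n\gg0$ one has
\[
\beta^A_n(M')+\beta^A_{n+1}(M')=
\begin{cases}
2\bettideg M&\text{if $M$ has complexity $c$,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{corollary}

\begin{proof}
By (c), the module $\Ext_R(M,k)$ has finite rank over $k[\chi_1,\dots,\chi_c]$, say $\rho$. Therefore
\[
\beta^R_n(M)+\beta^R_{n+1}(M)=\frac{\rho}{(c-1)!}\Bigl(\frac n2\Bigr)^{c-1}+o(n^{c-1})\,.
\]
Comparison with \eqref{eq:growth} shows that $\rho$ equals the right-hand side of the stated formula.

On the other hand, $\mathcal U^{-1}\Ext_R(M,k)$ is a graded free module of rank $\rho$ over $K[\chi_1^{\pm1}]$, so the ranks of any two consecutive components add up to $\rho$. Since $\pd_SM'$ is finite, (b) shows that $\eta$ acts bijectively on $\Ext_A(M',K)$ in high degrees. It remains to apply Proposition~\ref{prp:localize}.
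\end{proof}

\begin{theorem}
\label{thm:realize}
Let $(P,\fn,k)$ be a regular local ring of dimension $c$, and let $f_1,\dots,f_c$ be a regular sequence in $\fn^2$. Let $R=P/(f_1,\dots,f_c)$, with generic relation $W$ and generic hypersurface $A$.
\begin{enumerate}[\quad\rm(1)]
\item The ring $A$ is an isolated singularity.
\item If $M$ is a finitely generated $R$-module of complexity $c$, then $W$ has a reduced matrix factorization of size $\bettideg M$.
\item If $W$ has a reduced matrix factorization of size $\mu\ge1$, then there is a finitely generated $R$-module of complexity $c$ and Betti degree $2\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The ring $S$ is regular. Let $\fp$ be a prime ideal of $S$ containing $W$, and suppose $A_\fp$ is not regular, so that $W$ is in $\fp^2S_\fp$. The derivations $\partial/\partial z_i$ extend to $S$, and applying them to $W$ shows that $f_2,\dots,f_c$ are in $\fp$. Then $f_1$ is in $\fp$ as well, and hence $\fp=\fn S$.

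(2) Let $\sfD$ be the quotient of the bounded derived category of finitely generated $A$-modules by the perfect complexes. We use the following facts from \cite{Ei,Bu}. Taking cokernels is an equivalence from $\MF(W)$ to $\sfD$; in particular each object of $\sfD$ is isomorphic to a maximal Cohen--Macaulay module. For a finitely generated $A$-module $L$, the size of the corresponding object equals $\beta^A_n(L)$ for $n\gg0$. For modules $L_1$ and $L_2$, the map $\Ext^n_A(L_1,L_2)\to\Hom_{\sfD}(L_1,\shift^nL_2)$ is bijective for $n\gg0$, and $\eta$ induces an isomorphism $L_2\to\shift^2L_2$ in $\sfD$.

Corollary~\ref{cor:betti} thus yields, for each finitely generated $R$-module $M$,
\begin{equation}
\label{eq:size}
\size M'=
\begin{cases}
\bettideg M&\text{if $M$ has complexity $c$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
This proves (2).

(3) Let $\sfI$ be the full subcategory of $\sfD$ consisting of the objects isomorphic to $M'$ for some finitely generated $R$-module $M$. We claim that $\sfI$ is triangulated.

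The $A$-module $R'=A/(f_2,\dots,f_c)$ has finite projective dimension, so it is zero in $\sfD$. Hence the syzygy module $\Omega M$ of $M$ over $R$ satisfies $(\Omega M)'\cong\shift^{-1}M'$. Since $\shift^2$ is isomorphic to the identity, $\sfI$ is closed under shifts.

Let $g\colon M'\to N'$ be a morphism in $\sfD$. As $R$ is artinian, $N$ has finite length, so Proposition~\ref{prp:localize} and the facts above give
\[
\mathcal U^{-1}\Ext_R(M,N)\cong\bigoplus_{n\in\mathbb Z}\Hom_{\sfD}(M',\shift^nN')\,.
\]
Thus there are a polynomial $u\in\mathcal U$, of some degree $2m>0$, and a class $\zeta$ in $\Ext_R^{2m}(M,N)$ whose image in $\sfD$ is the composition
\[
M'\xra{\ g\ }N'\xra{\ u(z_1,\dots,z_c)\eta^m\ }\shift^{2m}N'\,.
\]
The second map is an isomorphism, because $u(z_1,\dots,z_c)$ is a unit in $S$. The class $\zeta$ is represented by an exact sequence of $R$-modules
\[
0\lra N\lra L\lra\Omega^{2m-1}M\lra0\,.
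\]
It follows that $L'$ is isomorphic in $\sfD$ to a shift of $\cone(g)$, and this proves the claim. As $\sfI$ contains $k'=K$, it contains every $A$-module of finite length.

Now let $X$ be the maximal Cohen--Macaulay $A$-module defined by a reduced matrix factorization of size $\mu$. By (1) it is free on the punctured spectrum, so $\Hom_{\sfD}(X,X)$ has finite length. Choose a system of parameters $x_1,\dots,x_{c-1}$ for $A$ that annihilates $\Hom_{\sfD}(X,X)$; it is a regular sequence on $X$. In $\sfD$ the module $X/x_1X$ is the cone of the zero endomorphism of $X$, and hence it is isomorphic to $X\oplus\shift X$. Iterating, we find that the module
\[
Y:=X/(x_1,\dots,x_{c-1})X
\]
is isomorphic in $\sfD$ to $X\oplus Z$ for some $Z$. It has finite length, so it is in $\sfI$.

The endomorphism $0\oplus\mathrm{id}_Z$ of $X\oplus Z$ has cone $X\oplus\shift X$. Therefore $X\oplus\shift X\cong M'$ for some finitely generated $R$-module $M$. Since $\size M'=2\mu$ is not zero, \eqref{eq:size} shows that $M$ has complexity $c$ and Betti degree $2\mu$.
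\end{proof}

\section{Betti degrees of modules}
\label{sec:betti}

In this section we prove the results on Conjectures~\ref{conj:BDC} and \ref{conj:BGS} announced in the Introduction. In the first two theorems $(P,\fn,k)$ is a regular local ring with regular system of parameters $t_1,\dots,t_c$, the elements $f_1,\dots,f_c$ form a regular sequence, and $R=P/(f_1,\dots,f_c)$. The form $q_c$ is the one in \eqref{eq:q}.

\begin{theorem}
\label{thm:quadric}
Assume $c\ge2$ and that $f_1-q_c,f_2,\dots,f_c$ are in $\fn^3$. The Betti degrees of the finitely generated $R$-modules of complexity $c$ are precisely the positive multiples of $2^{\lceil c/2\rceil}$.
\end{theorem}

\begin{proof}
The generic relation $W$ is congruent to $q_c$ modulo $\fn^3S$. Proposition~\ref{prp:clifford} gives a reduced matrix factorization of size $2^{\lceil c/2\rceil-1}$, and then Theorem~\ref{thm:realize} gives a module of complexity $c$ and Betti degree $2^{\lceil c/2\rceil}$. Direct sums of copies of it realize the other multiples.

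Conversely, an exact sequence of $R$-modules induces an exact triangle in $\MF(W)$. By Proposition~\ref{prp:clifford}, the function $M\mapsto\size M'$ is thus additive on exact sequences modulo $2^{\lceil c/2\rceil}$. The Poincar\'e series of $k$ over $R$ is $(1-t)^{-c}$, so \eqref{eq:size} gives $\size k'=2^{c-1}$. This is divisible by $2^{\lceil c/2\rceil}$ because $c\ge2$. Induction on the length of $M$ now shows that $2^{\lceil c/2\rceil}$ divides $\size M'$ for each finitely generated $M$, and \eqref{eq:size} completes the proof.
\end{proof}

For example, the theorem applies, for any field $k$, to the ring
\begin{equation}
\label{eq:ring}
k[[t_1,\dots,t_c]]/(q_c,\ t_1^3-t_2^3,\ t_3^3,\dots,t_c^3)\,.
\end{equation}

\begin{remark}
\label{rem:lefschetz}
When $c=2n$ and $\chr k$ is zero or larger than $n$, a module of least Betti degree over the ring \eqref{eq:ring} can be written down directly. By \cite{Sj}, the algebra $\Ext_R(k,k)$ is free of rank $2^c$ over $k[\chi_1,\dots,\chi_c]$. It is the Clifford algebra on elements $\xi_1,\dots,\xi_c$ of degree one, subject to $(\sum_i\lambda_i\xi_i)^2=\pm q_c(\lambda)\chi_1$. Set
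\[
w:=\xi_1\xi_2+\dots+\xi_{2n-1}\xi_{2n}\in\Ext^2_R(k,k)\,.
\]
In an exterior algebra this is the Lefschetz element used in \cite{IW}; it is nilpotent, and its kernel has rank about $2^c/\sqrt c$, up to a constant factor. Here, after inverting $\chi_1$, the elements $\pm\xi_{2i-1}\xi_{2i}/\chi_1$ are commuting idempotents. Hence multiplication by $w$ has eigenvalues $\pm j\chi_1$, for $0\le j\le n$, with multiplicities $\binom nj2^n$. Its kernel and cokernel both have rank $2^n$. The module $M$ in the extension $0\to k\to M\to\Omega k\to0$ defined by $w$ thus has Betti degree $2^n$.
\end{remark}

\begin{theorem}
\label{thm:deep}
Assume that $f_1,\dots,f_c$ are in $\fn(t_1^2,\dots,t_c^2)^2$. There is a finitely generated $R$-module of complexity $c$ and Betti degree $2^{\lceil3c/4\rceil}$. When $\chr P=2$ there is also one of Betti degree $2^{\lceil c/2\rceil+1}$.
\end{theorem}

\begin{proof}
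The generic relation satisfies the hypothesis of Corollary~\ref{cor:deep}. Apply Theorem~\ref{thm:realize} to the matrix factorizations obtained there.
\end{proof}

For $c\ge2$ the hypothesis holds whenever the relations are in $\fn^{c+3}$. It also holds for many group algebras.

\begin{corollary}
\label{cor:groups}
Let $k$ be a field of characteristic $p$ and $G$ a product of $c$ cyclic $p$-groups, each of order at least five. There is a finitely generated $kG$-module of complexity $c$ and Betti degree $2^{\lceil3c/4\rceil}$; for $p=2$ there is one of Betti degree $2^{\lceil c/2\rceil+1}$. Thus Conjecture~\ref{conj:BDC} fails over $kG$ if $c\ge8$, and also if $p=2$ and $c\ge6$.
\end{corollary}

\begin{proof}
One has $kG\cong k[[t_1,\dots,t_c]]/(t_1^{e_1},\dots,t_c^{e_c})$, where the $e_i\ge5$ are the orders of the cyclic factors. Hence Theorem~\ref{thm:deep} applies.
\end{proof}

Next we turn to lower bounds. In the following result the ring may have any dimension and any codimension.

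\begin{theorem}
\label{thm:three}
Let $R$ be a complete intersection and $M$ a finitely generated $R$-module of complexity $c\ge3$. Then $\bettideg M\ge4$.
\end{theorem}

\begin{proof}
Completing $R$ and enlarging its residue field does not change the Betti numbers of $M$. By \cite[Theorem~3.6]{Av1} we may then assume that $R=P/(f_1,\dots,f_c)$, where $f_1,\dots,f_c$ is a regular sequence in a local ring $P$ and $\pd_PM$ is finite. Let $A$ be the generic hypersurface; it is Cohen--Macaulay. By Corollary~\ref{cor:betti}, the $A$-module $M'$ has infinite projective dimension, and it suffices to prove that $\beta^A_n(M')\ge4$ for $n\gg0$.

The ideal $I=(f_2,\dots,f_c)$ of $A$ has grade $c-1\ge2$ and annihilates $M'$. A minimal $A$-free resolution of $M'$ is therefore locally split exact on $V:=\Spec A\setminus\Spec A/I$. Hence each syzygy module $L_n$ of $M'$ restricts to a locally free sheaf on $V$, of constant rank $\rho_n$ and with trivial determinant. One has $\beta^A_n(M')=\rho_n+\rho_{n+1}$.

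For $n\ge\dim A$ the module $L_n$ is maximal Cohen--Macaulay. As $I$ has grade at least two, it follows that $L_n=\Gamma(V,L_n)$, and likewise $A=\Gamma(V,\mathcal O_V)$. If $\rho_n\le1$, then the restriction of $L_n$ to $V$ is zero or isomorphic to $\mathcal O_V$, and so $L_n$ is free. This is impossible because $\pd_AM'$ is infinite. Thus $\rho_n\ge2$ for all $n\ge\dim A$, which gives the desired bound.
\end{proof}

\begin{corollary}
\label{cor:complete}
Conjecture~\ref{conj:BDC} holds for $c\le3$. For each $c\ge4$ it fails over an artinian algebra over any given field. The least Betti degree of a module of complexity four is $4$.
\end{corollary}

\begin{proof}
The cases $c\le2$ are in \cite[Remark~7.5.1]{AB}, and the case $c=3$ is Theorem~\ref{thm:three}. For $c\ge4$ one has $\lceil c/2\rceil<c-1$, so Theorem~\ref{thm:quadric} gives counterexamples over the ring \eqref{eq:ring}. For $c=4$ these attain the bound in Theorem~\ref{thm:three}.
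\end{proof}

It remains to compare the two conjectures. In the following definitions $k$ ranges over all algebraically closed fields of characteristic zero, and $\fn$ is the maximal ideal of $k[[t_1,\dots,t_c]]$. Let $\mu(c)$ be the least size of a non-zero reduced matrix factorization of a power series in $\fn^2$ that defines an isolated singularity. Let $\beta(c)$ be the least Betti degree of a module of complexity $c$ over a ring $k[[t_1,\dots,t_c]]/(f_1,\dots,f_c)$, where $f_1,\dots,f_c$ is a regular sequence in $\fn^2$.

\begin{theorem}
\label{thm:BGS}
For each $c\ge2$ one has
\[
\mu(c)\le\beta(c)\le2\mu(c)\le2^{\lceil c/2\rceil}\,.
\]
Moreover, the following conditions are equivalent.
\begin{enumerate}[\quad\rm(i)]
\item Conjecture~\ref{conj:BGS} holds in characteristic zero for all even $c$.
\item $\beta(c)\ge2^{c/2-2}$ for all $c\ge2$.
\item $\lim_{c\to\infty}\beta(c)^{1/c}=\sqrt2$.
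\end{enumerate}
\end{theorem}

\begin{proof}
In characteristic zero, a non-zero power series in $\fn^2$ defines an isolated singularity if and only if its partial derivatives generate an $\fn$-primary ideal. This condition is preserved by extensions of the coefficient field. Parts (1) and (2) of Theorem~\ref{thm:realize}, followed by extension of scalars from $K$ to its algebraic closure, thus give $\mu(c)\le\beta(c)$.

Let $W_0\in k[[t_1,\dots,t_c]]$ define an isolated singularity that has a reduced matrix factorization of size $\mu(c)$, and let $J$ be its Jacobian ideal. Since $\fn J^2$ is $\fn$-primary, we can choose $f_2,\dots,f_c$ in $\fn J^2$ such that $W_0,f_2,\dots,f_c$ is a regular sequence. Let $R$ be the quotient by this sequence. Its generic relation $W$, an element of $S=K[[t_1,\dots,t_c]]$, satisfies $W-W_0\in\fn J^2S$.

By Proposition~\ref{prp:tougeron} there are elements $t'_1,\dots,t'_c$ in $\fn S$ with $W=W_0(t')$. Substituting $t'$ for $t$ in the given matrices yields a reduced matrix factorization of $W$ of size $\mu(c)$. Theorem~\ref{thm:realize}(3) now gives $\beta(c)\le2\mu(c)$. The last inequality is Proposition~\ref{prp:clifford} applied to $q_c$.

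For the equivalences we use tensor products of matrix factorizations. Take two isolated singularities in disjoint sets of variables, with reduced factorizations of sizes $\mu_1$ and $\mu_2$. Their sum is an isolated singularity, and the tensor product is a reduced factorization of it of size $2\mu_1\mu_2$. In particular, adding the square of a new variable shows that $\mu(c+1)\le2\mu(c)$.

(i)$\implies$(ii). For even $c$ one has $\beta(c)\ge\mu(c)\ge2^{c/2-1}$. For odd $c$ one has $\beta(c)\ge\mu(c)\ge\frac12\mu(c+1)\ge2^{(c-3)/2}$.

(ii)$\implies$(iii). This follows from the bound $\beta(c)\le2^{\lceil c/2\rceil}$.

(iii)$\implies$(i). The $m$-fold tensor power of a factorization of size $\mu(c)$ shows that $\beta(mc)\le2\mu(mc)\le(2\mu(c))^m$. Taking $m$th roots and letting $m$ tend to infinity gives $2\mu(c)\ge2^{c/2}$. For even $c$ this is the bound in Conjecture~\ref{conj:BGS}.
\end{proof}

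\begin{remark}
The case $\chr k=2$ of Theorem~\ref{thm:quadric} is consistent with \cite{VB}. The lower bound proved there concerns differential modules with a free flag. The Betti degree, by contrast, is the size of a reduced matrix factorization obtained after inverting the cohomology operators, and such a factorization carries no flag. In the situation of Remark~\ref{rem:lefschetz}, the gain comes from the idempotents $\pm\xi_{2i-1}\xi_{2i}/\chi_1$, which exist only after that localization.
\end{remark}

\end{document}
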